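\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=25mm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Sf}{\mathcal{S}}
\newcommand{\eo}{\mathbf{e}_1}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\textbf{Limit laws of Kashaev invariants of hyperbolic knots via random matrix products}}

\vspace{5mm}

{\footnotesize \textbf{Keywords:} Kashaev invariant, quantum modular form, volume conjecture,

continued fraction, Farey fraction, stable law, random matrix product}
\end{center}
\begin{center}
Claude\\
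Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Bettin and Drappeau conjectured that for every hyperbolic knot, the logarithm of the Kashaev invariant at a random root of unity satisfies a stable limit law governed by the hyperbolic volume. This was known for the figure-eight knot, whose invariant is a sum of positive terms. We prove the conjecture for every knot which satisfies Zagier's modularity conjecture. In particular, it holds unconditionally for all hyperbolic knots other than $7_2$ with at most seven crossings. The proof writes the invariant as a coefficient of a product of analytic matrices along the Gauss map, and shows that this product typically has little cancellation.
\end{abstract}

\section{Introduction}

The purpose of this paper is to determine the size of the Kashaev invariant of a hyperbolic knot at a typical root of unity. Let $e(x)=e^{2\pi i x}$, and let $J_{K,N}$ be the $N$-colored Jones polynomial of a knot $K$, normalized to be $1$ for the unknot. For a reduced fraction $h/N$, put
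\[ J_K(h/N)=J_{K,N}(e(h/N)) . \]
Then $J_K(1/N)$ is the Kashaev invariant \cite{MM}, and the other values are its Galois conjugates. The volume conjecture \cite{KA} predicts that $\log |J_K(1/N)| \sim \frac{\Vol(K)}{2\pi}N$ if $K$ is hyperbolic. For the figure-eight knot,
\[ J_{4_1}(h/N)=\sum_{M=0}^{N-1} \exp \Big( 2 \sum_{n=1}^M \log |2 \sin (\pi nh/N)| \Big) \]
is an exponential moment of a Birkhoff sum for a circle rotation. For other knots, $J_K$ is a multiple sum of complex terms, and it is usually exponentially smaller than its largest term.

We write $\mathcal{F}_Q$ for the set of reduced fractions in $(0,1)$ with denominator at most $Q$, and $x\sim \mathrm{Unif}(\mathcal{F}_Q)$ for a uniformly chosen element. Convergence in distribution is denoted by $\overset{d}{\to}$, and $\mathrm{Stab}(1,1)$ is the law with characteristic function $\exp(-|t|(1+i\frac{2}{\pi}\mathrm{sgn}(t)\log|t|))$.

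Bettin and Drappeau \cite[Conjecture 2]{BD2} conjectured that $\log|J_K(x)|$ with $x \sim \mathrm{Unif}(\mathcal{F}_Q)$ converges to $\mathrm{Stab}(1,1)$ after normalization, for every hyperbolic knot. They proved the corresponding law of large numbers for $4_1$. They also showed that their conjecture follows if $\log|J_K(x)/J_K(1/x)|$ has a limit at every positive irrational and satisfies a uniform estimate. Aistleitner and Borda \cite{AB} proved almost everywhere continuity of this function for $4_1$, and deduced the limit law for that knot. Borda \cite{BO} extended the limit law to random reals, and carried the method over to the Birkhoff sums of $\{x\}-1/2$. These unconditional results all rest on the positivity of the summands. For the other hyperbolic knots, even the law of large numbers has remained open.

Our only hypothesis is Zagier's modularity conjecture \cite{ZA}, \cite[Conjecture 1]{BD2}, without its arithmetic part. Let $v=(\Vol(K)-i\,\mathrm{cs}(K))/(2\pi)$, where $\mathrm{cs}$ is the Chern--Simons invariant. We say that $K$ \emph{satisfies the modularity conjecture} if $J=J_K$ has the following property. For every $\gamma \in \mathrm{SL}(2,\Z)$ with $\gamma \infty \neq \infty$ there is a series $\Phi_\gamma \in \C[[1/X]]$, nonzero for $\gamma X=-1/X$, such that for each fixed rational $y$ with $J(y) \neq 0$ we have the asymptotic expansion
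\begin{equation}\label{zagier}
J(\gamma X) \sim J(y)\, X^{3/2} e^{vX} \Phi_\gamma (X) \qquad \textrm{as } X \to +\infty, \ X \in y+\Z .
\end{equation}
No uniformity in $\gamma$ or $y$ is assumed. Bettin and Drappeau \cite[Theorem 1]{BD2} proved \eqref{zagier} for all hyperbolic knots other than $7_2$ with at most seven crossings. For these knots the series for $\gamma X=-1/X$ has a nonzero constant term \cite{AH,OH1,OH2,OY}.

\begin{thm}\label{maintheorem} Let $K$ be a hyperbolic knot which satisfies the modularity conjecture, and let $x \sim \mathrm{Unif}(\mathcal{F}_Q)$. Then
\[ \frac{\log |J_K(x)|-E_Q}{\sigma_Q} \overset{d}{\to} \mathrm{Stab}(1,1) \qquad \textrm{as } Q \to \infty , \]
where $E_Q=\frac{6\Vol(K)}{\pi^3}\log Q \log \log Q+D_K \log Q$ with a constant $D_K \in \R$, and $\sigma_Q=\frac{3\Vol(K)}{\pi^2}\log Q$. In particular, this holds unconditionally for
$K=4_1, 5_2, 6_1, 6_2, 6_3, 7_3, 7_4, 7_5, 7_6, 7_7$.
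\end{thm}

\noindent Thus Zagier's conjecture implies that of Bettin and Drappeau, knot by knot. We do not prove any new case of the former. For the knots in Theorem \ref{maintheorem}, it follows that $J_K(x) \neq 0$ for almost all $x \in \mathcal{F}_Q$, and that the volume can be read off at a typical root of unity:
\[ \frac{\log|J_K(x)|}{\log Q \log \log Q} \to \frac{6}{\pi^3}\Vol(K) \qquad \textrm{in probability.} \]

The hypothesis and the conclusion concern very different fractions. In \eqref{zagier} one partial quotient tends to infinity while all others are fixed, whereas a typical $x \in \mathcal{F}_Q$ has order $\log Q$ partial quotients. To pass from one to the other, we complete $J_K$ to a vector $F$ with an exact transformation law $F(-1/X)=A(X)F(X)$. The matrix $A$ solves a linear difference equation, and this turns \eqref{zagier} into a uniform estimate with an exponentially small error. The value $J_K(x)$ then becomes a coefficient of a random product of matrices with heavy tails.

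For independent matrices, stable limit laws were proved by Hennion and Herv\'e \cite{HH} under positivity, and by P\'eneau \cite{PE} under algebraic assumptions. In our product each factor depends on the whole tail of the continued fraction, and there can be invariant subspaces. We combine the classical arguments of Furstenberg \cite{FU} and Breiman \cite{BR} with an estimate obtained by exposing the partial quotients from both ends.

Section \ref{quantumsection} contains the statements on the vector $F$ and the matrix $A$, and Section \ref{limitsection} the general form of the limit laws. They are proved in Sections \ref{vectorsection}--\ref{proofsection}.

\section{Connections to quantum modular forms}\label{quantumsection}

We call $F:\Q/\Z \to \C^d$ a \emph{modular vector} if for every real $X_0 \neq 0$ there is a matrix function $A$, meromorphic at $X_0$, such that
\begin{equation}\label{modular}
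F(-1/X)=A(X)F(X)
\end{equation}
for all rational $X \neq X_0$ close to $X_0$. Garoufalidis and Zagier \cite{GZ} discovered transformation laws of this kind for Kashaev invariants in examples, and predicted them in general. See also \cite{GGMW,GW} for their relation to state integrals and $q$-holonomic modules. We need the following form of this principle.

\begin{thm}\label{vectortheorem} For every knot $K$, the function $J_K$ is the first coordinate of a modular vector.
\end{thm}

Once this is proved, we use only three properties of a function $J:\Q/\Z \to \C$.
\begin{enumerate}
\item[(A)] $J$ is the first coordinate of a modular vector.
\item[(B)] $J(-x)=\overline{J(x)}$, and $J(x)\neq 0$ if the denominator of $x$ is prime.
\item[(C)] $J$ satisfies \eqref{zagier} with some $v \in \C$, and $\Phi_\gamma \neq 0$ for $\gamma X=-1/X$.
\end{enumerate}
Property (B) holds for every $J_K$. Indeed, $J_{K,N} \in \Z[q^{\pm 1}]$ and $J_{K,N}(1)=1$, so $J_K(h/p) \equiv 1$ modulo the nonunit $1-e(h/p)$ for every prime $p$.

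We write $V=\re v$, $v_+=v$, $v_-=\bar v$, and $\eo=(1,0,\ldots,0)$ for the first coordinate functional. The next result says that $A(X)$ has rank one up to an exponentially small relative error.

\begin{thm}\label{asymptoticstheorem} Assume (A)--(C), and let $F$ be a modular vector of the smallest possible dimension with first coordinate $J$. Then $A$ is unique, and meromorphic near $\R \setminus \{0\}$. There are $\delta, X_0>0$ such that for each sign $\sigma$, in the half-strip $\sigma \re X>X_0$, $|\im X|<\delta$,
\[ A(X)=\varphi_\sigma(X)\eo+R_\sigma(X)C_\sigma(X), \qquad |\det A(X)|=e^{O(|X|)}|\det C_\sigma(X)| . \]
Here $C_\sigma$ is $1$-periodic and meromorphic with $\det C_\sigma \not\equiv 0$, and $R_\sigma(X)=O(e^{(V-\delta)|X|})$ is holomorphic. The column $\varphi_\sigma$ is holomorphic, and
\[ \varphi_\sigma(X) \sim (\sigma X)^{3/2}e^{\sigma v_\sigma X}\hat\varphi_\sigma(X), \qquad \hat\varphi_\sigma \in \C((1/X))^d, \qquad \eo\hat\varphi_\sigma \neq 0 . \]
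\end{thm}

\section{Limit laws}\label{limitsection}

Theorem \ref{maintheorem} is a consequence of an approximate formula for $\log|J(x)|$ in terms of the continued fraction of $x$.

\begin{thm}\label{rationaltheorem} Assume (A)--(C). There is a constant $\lambda \in \R$ such that for $x=[0;b_1,\ldots,b_L] \sim \mathrm{Unif}(\mathcal{F}_Q)$, written with $b_L \ge 2$,
\[ \frac{\log|J(x)|-V(b_1+\cdots+b_L)-\lambda L}{\log Q} \to 0 \qquad \textrm{in probability as } Q \to \infty . \]
\end{thm}

\noindent With $\gamma_0$ denoting Euler's constant, the constant in Theorem \ref{maintheorem} is
\begin{equation}\label{DK}
D_K=\frac{6\Vol(K)}{\pi^3}\Big( \log \frac{6}{\pi}-\gamma_0 \Big)+\frac{12 \log 2}{\pi^2}\lambda .
\end{equation}
Theorem \ref{rationaltheorem} also gives the joint distribution for two knots $K,K'$ satisfying the modularity conjecture. It is supported on a line in the limit, since for some constant $c$,
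\[ \frac{\log|J_K(x)|}{\Vol(K)}-\frac{\log|J_{K'}(x)|}{\Vol(K')}=(c+o(1))\log Q \qquad \textrm{in probability.} \]

The same results hold along the convergents to a random real number.

\begin{thm}\label{realtheorem} Assume (A)--(C). Let $\alpha=[0;b_1,b_2,\ldots]$ have an absolutely continuous distribution on $[0,1]$, and let $x_n=[0;b_1,\ldots,b_n]$. Then
\[ \frac{\log|J(x_n)|-V(b_1+\cdots+b_n)}{n} \to \lambda \qquad \textrm{in probability as } n \to \infty. \]
For $K$ as in Theorem \ref{maintheorem}, we have $(\log|J_K(x_n)|-E_Q)/\sigma_Q \overset{d}{\to} \mathrm{Stab}(1,1)$ with $\log Q=\frac{\pi^2}{12 \log 2}n$.
\end{thm}

The idea is as follows. By Theorem \ref{asymptoticstheorem}, a large partial quotient $b$ multiplies the length of the current vector by about $e^{Vb}$, unless the first coordinate of that vector is small. If the relative size of this coordinate is $e^{-Y}$, the loss in the exponent is of order at most $\min\{b,Y\}$. Since $b$ has infinite mean, we need a tail estimate for $Y$. This is Lemma \ref{keylemma}, which takes the place of positivity. It makes the losses integrable, so that they only affect $\lambda$.

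\section{The modular vector of a knot}\label{vectorsection}

\subsection{Deformed state sums}

Fix a diagram of $K$ with $c \ge 1$ crossings. Let $x=h/N$ be reduced, let $q=e(x)$, and let $[n] \in \{0,\ldots,N-1\}$ be the residue of $n$ modulo $N$. Kashaev's $R$-matrix (see \cite{MM}, \cite[Section 2]{OH1}, \cite[Section 3]{YO}) and Galois conjugation give
\begin{equation}\label{statesum}
J_K(x)=\pm q^{\beta}N^c \sum_{k \in (\Z/N\Z)^r} q^{\mu_0 \cdot k}\,\Theta(k) \prod_{i=1}^{4c} \frac{1}{(q^{\varepsilon_i};q^{\varepsilon_i})_{[n_i(k)]}} .
\end{equation}
The overall sign, $\beta \in \Z$, $\mu_0 \in \Z^r$, $\varepsilon_i=\pm 1$ and the integral affine forms $n_i(k)=\lambda_i(k)+\beta_i$ depend only on the diagram. The forms are grouped into $c$ quadruples, and the forms in each quadruple add up to the constant $-1$. Finally, $\Theta(k)=1$ if the residues $[n_i(k)]$ add up to $N-1$ in each quadruple, and $\Theta(k)=0$ otherwise.

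We remove the cutoff $\Theta$ by a deformation. Define $g_n(u,q)$ for $n \in \Z$ by $g_0=1$ and $g_{n-1}=(1-uq^n)g_n$. For an integer $s \ge 0$ and $\mu \in \Z^r$, let
\[ T_s(k;u,q)=\prod_{i=1}^{4c} g_{n_i(k)+s}(u,q^{\varepsilon_i}), \qquad D_{s,\mu}(u,x)=\sum_{k \in (\Z/N\Z)^r}q^{\mu \cdot k}\,T_s(k;u,q) . \]
Since $g_{n+N}=g_n/(1-u^N)$, the summand is $N$-periodic in $k$. Moreover, a quadruple contributes $\prod_i g_{[n_i(k)+s]}$, which is holomorphic at $u=1$, times $1-u^N$ raised to the integer power
\[ \frac{1}{N}\Big( \sum_i [n_i(k)+s]+1-4s \Big) . \]
This exponent is nonnegative if $N \ge 4s$, so $D_{s,\mu}$ is then holomorphic at $u=1$. If $s=0$, the exponent is at least $1$, with equality exactly when the residues add up to $N-1$. By \eqref{statesum}, the coefficient of $(u-1)^c$ in $D_{0,\mu_0}(u,x)$ is therefore $\pm q^{-\beta}J_K(x)$.

Let $\mathcal{D}$ be the set of the Taylor coefficients at $u=1$ of order at most $c$ of all $D_{s,\mu}$. We view them as functions on $\Q/\Z$, defined up to finitely many values.

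\begin{lem}\label{ranklemma} The span of $\mathcal{D}$ over the field $\C(q)$ is finite-dimensional.
\end{lem}

\begin{proof} This is an instance of the finiteness theorem for $q$-holonomic modules \cite{SA}, and we include the dimension count. Consider the functions $P\,T_s$, where $s \ge 0$ and $P$ is a polynomial over $\C(q)$ in $u$ and $q^{\pm k_1},\ldots,q^{\pm k_r}$. Identify two of them if they agree at all roots of unity $q$ of large order, and let $\mathcal{M}$ be the resulting $\C(q)[u]$-module modulo $(u-1)^{c+1}$. The operator $W_j$ of multiplication by $q^{k_j}$ and the shift $L_j:k_j \mapsto k_j+1$ act on $\mathcal{M}$. They satisfy $L_jW_j=qW_jL_j$, and operators with different indices commute.

Fix a large integer $b$, and then a large $C$. Let $\mathcal{M}_n$ be the $\C(q)$-span of the elements $u^iq^{\mu\cdot k}T_{bn}$ with $0 \le i \le c$ and $|\mu| \le Cn$. By the recursion for $g_n$, these spaces increase to $\mathcal{M}$, and $L_j,W_j$ map $\mathcal{M}_n$ into $\mathcal{M}_{n+1}$. Clearly $\dim \mathcal{M}_n \ll n^r$.

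The images of $\ker(L_r-1) \cap \mathcal{M}_n$ under $W_r^i$, $0 \le i \le n$, lie in $\mathcal{M}_{2n}$ and in distinct eigenspaces of $L_r$. Hence this kernel has dimension $O(n^{r-1})$. The image of $\mathcal{M}_{n+1}$ in $\mathcal{M}/(L_r-1)\mathcal{M}$ thus has dimension at most $\dim \mathcal{M}_{n+1}-\dim \mathcal{M}_n+O(n^{r-1})$. The dimension of the image increases with $n$, so averaging over $[n,2n]$ shows that it is $O(n^{r-1})$. Repeating the argument with $L_{r-1},\ldots,L_1$, we find that $\mathcal{M}/\sum_j (L_j-1)\mathcal{M}$ is finite-dimensional. Summing over $k$ and taking a Taylor coefficient of order at most $c$ is a linear map which factors through this quotient.
\end{proof}

\subsection{Reciprocity}

\begin{lem}\label{reciprocitylemma} Given $s,\mu$ and a real $x_0 \neq 0$, there are an integer $s''$ and finitely many functions $I_\nu(x,\zeta)$, holomorphic near $(x_0,0)$, such that for all rational $x \neq x_0$ close to $x_0$,
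\[ D_{s,\mu}(e(\zeta),x)=\sum_\nu I_\nu(x,\zeta)\,D_{s'',\nu}(e(\zeta/x),-1/x) \qquad \textrm{for all small } \zeta. \]
\end{lem}

The proof is a multidimensional Abel--Plana summation. Related contour arguments appear in \cite{BD2,GK}.

\begin{proof} Changing the signs of $\mu$ and of all $\varepsilon_i$ amounts to $x \mapsto -x$, so we may assume $x_0>0$. Let $(x,\zeta)$ range over a small complex neighborhood of $(x_0,0)$, and write $u=e(\zeta)$, $\tilde u=e(\zeta/x)$, $\tilde q=e(-1/x)$.

\emph{Step 1: the summand.} Let $H_+(t;x)=\Phi_{\mathsf b}(it/\mathsf b+i(\mathsf b-\mathsf b^{-1})/2)$ with $\mathsf b=\sqrt x$, where $\Phi_{\mathsf b}$ is Faddeev's quantum dilogarithm. For $\im x>0$ this equals $(qe(t);q)_\infty/(\tilde q e(t/x);\tilde q)_\infty$. Put $H_-(t;x)=\overline{H_+(\bar t;\bar x)}$. We use the following standard facts \cite[Appendix A]{AK}. The functions $H_\varepsilon$ are holomorphic for $\re(t/\sqrt x)<\re(1/\sqrt x)$, and nonzero at $t=0$. They are $O(e^{C|t|})$ in each strip $-R \le \re(t/\sqrt x) \le 0$, and
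\begin{equation}\label{Heq}
H_\varepsilon(t-x)=(1-e(\varepsilon t))H_\varepsilon(t), \qquad H_\varepsilon(t-1)=\big(1-e(\varepsilon(t-1)/x)\big)H_\varepsilon(t) .
\end{equation}
Induction on $n$ and $m$ gives
\[ g_n(u,q^\varepsilon)=\frac{H_\varepsilon(\varepsilon \zeta+nx-m)}{H_\varepsilon(\varepsilon\zeta)}\,g_m(\tilde u,\tilde q^\varepsilon), \qquad n,m \in \Z . \]
Hence for every $s' \ge 0$ and all $k,m \in \Z^r$,
\begin{equation}\label{summand}
q^{\mu \cdot k}T_s(k;u,q)=\Psi(kx-m)\,T_{s'}(m;\tilde u,\tilde q),
\end{equation}
where
\[ \Psi(t)=e(\mu \cdot t)\prod_{i=1}^{4c}\frac{H_{\varepsilon_i}\big(\varepsilon_i\zeta+\lambda_i(t)+(\beta_i+s)x-\beta_i-s'\big)}{H_{\varepsilon_i}(\varepsilon_i\zeta)} . \]
Fix a tube $\{t \in \C^r : |\re(t_j/\sqrt x)|<R \textrm{ for all } j\}$ with $R$ large in terms of $r$ and $x_0$. For large $s'$, the function $\Psi$ is holomorphic and $O(e^{C|t|})$ in this tube.

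\emph{Step 2: a Koszul complex.} Consider finite formal expressions $f=\sum_\nu P_\nu(t)w^\nu T_{s'}$ with $P_\nu$ holomorphic in $(t,x,\zeta)$. Here $w_j$ stands for $\tilde q^{m_j}$, and $T_{s'}$ for $T_{s'}(m;\tilde u,\tilde q)$. By the recursion for $g_n$, the term $T_{s'}$ is a Laurent polynomial in $w$ times $T_{s'+1}$, and we identify expressions accordingly. The commuting substitutions
\[ S_j: (t_j,m_j) \mapsto (t_j+1,m_j-1) \]
then act on expressions. Each application raises $s'$ and shrinks the tube by a bounded amount. The $S_j$ commute with multiplication by $z_i:=e(t_i/x)/w_i$. Setting $z_i=1$ will mean substituting $w_i=e(t_i/x)$ in the Laurent polynomial. The second identity in \eqref{Heq} shows, factor by factor, that $(S_j-1)(\Psi T_{s'})$ vanishes at $z=(1,\ldots,1)$.

Call $f$ \emph{rapid} if $P_\nu(t) \ll e^{-|t|}$ for all $\nu$. Let $\chi_+(t)=\int_{-\infty}^{-it/\sqrt x}e^{-\pi y^2}\,\mathrm{d}y$ and $\chi_-=1-\chi_+$. The entire function $\chi_\pm$ has Gaussian decay as $\im(t/\sqrt x) \to \mp\infty$. Thus rapid expressions are preserved by $S_j$, and by multiplication by $\chi_\pm(t_j)z_j^{\pm n}$ for $n \ge 0$. Put $\kappa_{j,L}=\chi_+(t_j)z_j^L+\chi_-(t_j)z_j^{-L}$, which equals $1$ at $z_j=1$. For large $L$, the expression
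\[ f_0=\kappa_{1,L}\cdots\kappa_{r,L}\,\Psi T_{s'} \]
is rapid, and $(S_j-1)f_0$ still vanishes at $z=(1,\ldots,1)$.

Adjoin anticommuting variables $\theta_j,\eta_j$, $1 \le j \le r$, and let
\[ \partial=\sum_j (z_j-1)\frac{\partial}{\partial\theta_j}, \qquad \mathsf d=\sum_j \eta_j(S_j-1). \]
Then $\partial^2=\mathsf d^2=\partial \mathsf d+\mathsf d\partial=0$. We claim that if $f$ is rapid, $\partial f=0$, and the part of $f$ of degree zero in $\theta$ vanishes at $z=(1,\ldots,1)$, then $f=\partial f'$ with $f'$ rapid.

To see this, write $f$ with a common $T_{s'}$, and take $L$ larger than all exponents $|\nu_j|$ occurring in it. On Laurent polynomials define $\Pi_jP=\kappa_{j,L}\cdot P|_{z_j=1}$ and $Q_jP=(P-\Pi_jP)/(z_j-1)$. Explicitly,
\[ \Pi_jw^\nu=w^\nu\big(\chi_+z_j^{\nu_j+L}+\chi_-z_j^{\nu_j-L}\big), \qquad
Q_jw^\nu=w^\nu\Big(\chi_+\frac{1-z_j^{\nu_j+L}}{z_j-1}+\chi_-\frac{1-z_j^{\nu_j-L}}{z_j-1}\Big), \]
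where $\chi_\pm=\chi_\pm(t_j)$. Both operators preserve rapidity when $|\nu_j|<L$, and they do not change the other exponents. We have $(z_j-1)Q_j=1-\Pi_j$ and $Q_j(z_j-1)=1$. Extend $\Pi_j$ by zero to terms containing $\theta_j$. Then $\mathsf h=\sum_j\theta_jQ_j\Pi_{j-1}\cdots\Pi_1$ satisfies $\partial \mathsf h+\mathsf h\partial=1-\Pi_r\cdots\Pi_1$, so $f'=\mathsf hf$ proves the claim.

By the claim we can successively find rapid elements $f_p$, of degree $p$ both in $\theta$ and in $\eta$, with $\partial f_{p+1}=-\mathsf df_p$ for $0 \le p<r$. Indeed, $\partial \mathsf df_p=\mathsf d^2f_{p-1}=0$ for $p \ge 1$. Let $f^{(j)}$ be the coefficient of $\prod_{l>j}\theta_l\eta_l$ in $f_{r-j}$. The coefficient of $\eta_j\prod_{l>j}\theta_l\eta_l$ in the equation with $p=r-j$ reads
\begin{equation}\label{descent}
(S_j-1)f^{(j)}=\pm(z_j-1)f^{(j-1)}+\sum_{i<j}(z_i-1)f'_i+\sum_{l>j}(S_l-1)f'_l
\end{equation}
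with rapid $f_i',f_l'$.

\emph{Step 3: residues.} Now let $x=h/N$ and $u^N \neq 1$. Expressions become functions of $t$ and $m \in (\Z/h\Z)^r$, and $z_j=e((t_j+m_j)/x)$. Fix an irrational $\rho \in (0,1)$, and define
\[ \Lambda_j(f)=\sum_{m}\ \sum_{t_1,\ldots,t_j}\ \int_{(\rho+i\R)^{r-j}}f \,\mathrm{d}t_{j+1}\cdots\mathrm{d}t_r , \]
where $t_i$, $i \le j$, runs over the points of $(\rho,\rho+1)$ with $z_i=1$. Apply to \eqref{descent} all these sums and integrals except those over $t_j$ and $m_j$. The last two sums in \eqref{descent} disappear, the second one by Cauchy's theorem. We are left with $(S_j-1)\phi=\pm(z_j-1)\psi$, where $\phi(t_j,m_j)$ and $\psi(t_j,m_j)$ come from $f^{(j)}$ and $f^{(j-1)}$. The residue theorem gives
\[ \pm\Lambda_{j-1}(f^{(j-1)})=\sum_{m_j}\Big(\int_{\rho+1+i\R}-\int_{\rho+i\R}\Big)\frac{\phi}{z_j-1}\,\mathrm{d}t_j=x\,\Lambda_j(f^{(j)}) . \]
The points $(t,m)$ in $\Lambda_r$ correspond bijectively to $k \in (\Z/N\Z)^r$ via $kx=t+m$. By \eqref{summand},
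\[ D_{s,\mu}(u,x)=\Lambda_r(f_0)=\pm x^{-r}\Lambda_0(f^{(0)}). \]
Writing $f^{(0)}=\sum_\nu P_\nu w^\nu T_{s''}$, we obtain the lemma with $I_\nu=\pm x^{-r}\int_{(i\sqrt x\,\R)^r}P_\nu(t)\,\mathrm{d}t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vectortheorem}] Let $F$ consist of $J_K$ and a finite spanning subset of $\mathcal{D}$ from Lemma \ref{ranklemma}. Comparing Taylor coefficients in Lemma \ref{reciprocitylemma}, we express $F(x)$ near $x_0$ in terms of finitely many elements of $\mathcal{D}$ evaluated at $-1/x$, with holomorphic coefficients. These elements are combinations of the coordinates of $F(-1/x)$, with coefficients rational in $e(-1/x)$. This is \eqref{modular} with $X=-1/x$.
\end{proof}

\section{The matrix $A$}\label{matrixsection}

From now on $J$ satisfies (A)--(C), and $F$ is a modular vector with first coordinate $J$ and of minimal dimension $d$.

\subsection{Independence and the difference equation}

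\begin{lem}\label{independencelemma} If a row vector $\ell$ is meromorphic at a real point, and $\ell F=0$ at all rationals in a punctured neighborhood of that point, then $\ell=0$.
\end{lem}

\begin{proof} Let $d(x)$ be the dimension, over the meromorphic germs at $x$, of the span of the punctured germs at $x$ of the coordinates of $F$. We have $d(x') \le d(x)$ for $x'$ near $x$. Also $d(x+1)=d(x)$, and $d(-1/x)=d(x)$ for $x \neq 0$ by \eqref{modular}. The set where $d(x)$ is minimal is thus open and invariant under these maps. All their orbits are dense, so $d(x)$ is constant.

Choose coordinates, including $J$, which form a basis at one point. A basis at any point remains a basis at all nearby points, and our coordinates are expressed in it by a meromorphic matrix. By the identity theorem for its determinant, the set where our coordinates form a basis is open and closed. Hence they form a basis everywhere, and so they form a modular vector. By minimality, there are $d$ of them.
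\end{proof}

The germs $A$ in \eqref{modular} are therefore unique. They glue to a meromorphic function near $\R\setminus\{0\}$ with $A(-1/X)A(X)=\mathrm{Id}$. Since $-1/(X+1) \equiv -1/(-1-1/X) \pmod 1$, we also have
\begin{equation}\label{difference}
A(X+1)=B(X)A(X), \qquad \textrm{where } B(X)=A(-1-1/X) .
\end{equation}
The point is that $B$ is meromorphic at $\infty$. Moreover, $F(-1/(X+1))=B(X)F(-1/X)$ for all rational $X$ with $|X|$ large. Consequently $A$ is meromorphic in a strip of fixed width around $\{X \in \R: |X| \ge 1\}$, and there is a finite set $Z_0 \subset \R/\Z$ with the following property. If $X$ is real, $|X| \ge 1$ and $X \notin Z_0$ modulo $1$, then $A$ is holomorphic and invertible at $X$, and \eqref{modular} holds if $X$ is rational.

\subsection{Stable families of bundles}

Let $\I$ be the disjoint union of $I_+=[0,1]$ and $I_-=[-1,0]$. For an integer $a \ge 1$ and $y \in I_\sigma$, put
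\[ \tau_a y=-\frac{1}{y+\sigma a} \in I_{-\sigma}, \qquad A_a(y)=A(y+\sigma a) . \]
Up to sign, the $\tau_a$ are the inverse branches of the Gauss map. For a word $\omega=(a_1,\ldots,a_n)$, let $\tau_\omega=\tau_{a_n}\circ\cdots\circ\tau_{a_1}$, and let $A_\omega$ be the corresponding product. Thus $F(\tau_\omega y)=A_\omega(y)F(y)$ for all but finitely many rational $y$.

A \emph{bundle} over a closed interval is a subspace of $\mathfrak{M}^d$, where $\mathfrak{M}$ is the field of functions meromorphic near the interval. It has a fiber $U(y) \subset \C^d$ of constant dimension at every point. Intersections of bundles agree with intersections of fibers outside a finite set. The pull-back $(\tau_a^*U)(y)=A_a(y)^{-1}U(\tau_ay)$ takes bundles over $I_{-\sigma}$ to bundles over $I_\sigma$. By the identity theorem it is injective, and it preserves non-inclusions.

A finite family $\Sf=\Sf_+\cup\Sf_-$ of bundles over $I_+$ and $I_-$ is \emph{stable} if it is closed under all $\tau_a^*$. Each $\tau_a^*:\Sf_{-\sigma}\to\Sf_\sigma$ is then a bijection. A \emph{stable pair} is a stable family with one bundle over each half.

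\begin{lem}\label{stablelemma} \begin{enumerate}
\item[(i)] A stable pair is the restriction of a single $1$-periodic bundle $U$ on $\R$ with $A(X)U(X)=U(-1/X)$. If $U \subset \ker\eo$, then $U=0$.
\item[(ii)] Let $\Sf$ be a stable family of nonzero bundles. Suppose that for all large $a$ and all $U \in \Sf$, the inclusion $U \subset \ker\eo$ implies $\tau_a^*U \subset \ker\eo$. Then no member of $\Sf$ lies in $\ker\eo$.
\end{enumerate}
\end{lem}

\begin{proof} Let $\Sf$ be stable. Each member of $\Sf_\sigma$ has the form $\tau_1^*U$, and so continues meromorphically along $\sigma[0,\infty)$. The translation $(\vartheta W)(y)=W(y+\sigma)$ satisfies $\tau_{a+1}^*=\vartheta\tau_a^*$. Hence $\vartheta$ permutes $\Sf_\sigma$, and all members extend periodically to $\R$.

(i) Here $U_\pm$ are $1$-periodic, and $A(X)U_\sigma(X)=U_{-\sigma}(-1/X)$ for $\sigma X>0$ by analytic continuation. Apply both sides of \eqref{difference} to $U_+(X)$ with $X>0$. We get $U_-(-1/(X+1))=U_+(-1/(X+1))$, so $U_+=U_-=:U$. If $U \subset \ker\eo$, choose a basis of the annihilator of $U$ which consists of $1$-periodic meromorphic rows and starts with $\eo$. Applying these rows to $F$ gives a modular vector of dimension $d-\operatorname{rank}U$ with first coordinate $J$. Thus $U=0$.

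(ii) The set of members lying in $\ker\eo$ is preserved by $\vartheta^{\pm1}$ and by $\tau_a^*$ for large $a$. Hence it is stable. The sums of its members over each half form a stable pair, which is zero by (i).
\end{proof}

\begin{lem}\label{observablelemma} \begin{enumerate}
\item[(i)] Over each $I_\sigma$, the rows $\eo A_\omega$ span $\mathfrak{M}^d$.
\item[(ii)] If $\ell$ is a meromorphic row over $I_\sigma$, and $\ell(y)F(y)=0$ for all but finitely many rational $y \in I_\sigma$ with $J(y)\neq0$, then $\ell=0$.
\end{enumerate}
\end{lem}

\begin{proof} (i) Let $U_\sigma$ be the common kernel of these rows, the empty word included. Then $U_\sigma \subset \tau_a^*U_{-\sigma}$ for both signs, and comparing ranks gives equality. By Lemma \ref{stablelemma} (i), $U_\sigma=0$.

(ii) Call a finite union of bundles over $I_\sigma$ a \emph{cover} if its fibers contain $F(y)$ for all but finitely many rational $y \in I_\sigma$. The intersection of two covers is a cover, and finite unions of subspaces satisfy the descending chain condition. So there is a smallest cover. Let $\Sf_\sigma$ be the list of its maximal bundles; they are nonzero by (B). The pull-back $\tau_a^*\Sf_{-\sigma}$ also gives a cover, which must contain the smallest one. The vector which counts the maximal bundles of rank $d,d-1,\ldots$ strictly increases in the lexicographic order under a proper inclusion of unions. Using both signs, we conclude that $\tau_a^*\Sf_{-\sigma}=\Sf_\sigma$.

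If $W \in \Sf$ does not lie in $\ker\eo$, then by minimality there is a rational $y \notin Z_0$ with $F(y) \in W(y)$ and $J(y) \neq 0$. By (B) and (C), $J(\tau_ay)\neq0$ for all large $a$. Thus $W=\tau_a^*U$ implies $U \not\subset\ker\eo$ for large $a$. By Lemma \ref{stablelemma} (ii), no member of $\Sf$ lies in $\ker\eo$. By assumption $\ker\eo\cup\ker\ell$ is a cover, so all members of $\Sf_\sigma$ lie in $\ker\ell$. Now Lemma \ref{independencelemma} gives $\ell=0$.
\end{proof}

\subsection{Asymptotics of $A$}

We use the theorem of Birkhoff and Trjitzinsky \cite{BT}, in the form proved by Immink \cite{IM}; see also \cite{PS}. Let $B$ be a matrix function meromorphic at $\infty$ with $\det B\not\equiv0$. Then in a half-strip $\re X>X_0$, $|\im X|<1$, the equation $\mathsf Y(X+1)=B(X)\mathsf Y(X)$ has a holomorphic invertible solution
\[ \mathsf Y(X)=P(X)\bigoplus_j E_j(X)X^{L_j}, \qquad E_j(X)=\exp\big(s_jX\log X+c_jX+Q_j(X)\big). \]
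Here $P$ has an asymptotic expansion $\hat P \in \mathrm{GL}(d,\C((X^{-1/p})))$ for some $p\ge1$, the $L_j$ are constant matrices, $s_j \in \Q$, and $Q_j$ is a linear combination of the powers $X^{k/p}$, $0<k<p$. The triples $(s_j,e^{c_j},Q_j)$ are distinct, and are uniquely determined by $B$. In particular, the set of triples with $s_j=0$ is invariant under $X^{1/p}\mapsto e(1/p)X^{1/p}$.

\begin{proof}[Proof of Theorem \ref{asymptoticstheorem}] By (B), the expansion \eqref{zagier} has a complex conjugate counterpart as $X\to-\infty$. It is thus enough to treat $\sigma=+$. By Lemma \ref{observablelemma} (i), the coordinates of $F(-1/X)$ are linear combinations of finitely many $J(\tau_\omega(-1/X))$, with coefficients meromorphic at $X=\infty$. Hence (C) gives a vector $\hat\varphi \in \C((1/X))^d$ with $\eo\hat\varphi\neq0$ such that
\[ F(-1/X)\sim J(y)X^{3/2}e^{vX}\hat\varphi(X), \qquad X \in y+\Z, \]
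whenever $J(y)\neq0$.

By \eqref{difference}, $C=\mathsf Y^{-1}A$ is $1$-periodic. Let $C_j$ be its $j$th block of rows, and let $z_j=C_jF$. Let $\mathcal{Y}$ be the set of rationals $y \in (0,1)\setminus Z_0$ with $J(y)\neq0$. By Lemma \ref{observablelemma} (ii), no $z_j$ vanishes on all of $\mathcal{Y}$. With $\hat\psi=\hat P^{-1}\hat\varphi$, we have
\begin{equation}\label{blocks}
E_j(X)X^{L_j}z_j(y)\sim J(y)X^{3/2}e^{vX}\hat\psi_j(X), \qquad X \in y+\Z,\ y \in \mathcal{Y}.
\end{equation}

For real $X$, the function $\log|E_j(X)|-VX$ either vanishes identically, or tends to $\pm\infty$ at least as fast as a power of $X$. The limit $+\infty$ is impossible by \eqref{blocks}. Call the block \emph{small} if the limit is $-\infty$, in which case $\hat\psi_j=0$. Since $\hat\psi\neq0$, some block $j$ is not small, and then $|E_j(X)|=e^{VX}$. Choose $y \in \mathcal{Y}$ with $z_j(y)\neq0$. Then $\hat\psi_j\neq0$, and both $X^{L_j}z_j(y)$ and $X^{3/2}\hat\psi_j(X)$ change by a relative amount $O(1/X)$ under $X\mapsto X+1$. By \eqref{blocks}, the same is true of $e^{vX}/E_j(X)$. This forces $e^{c_j}=e^v$ and $Q_j=0$. So exactly one block is not small, and for it we may take $E_j(X)=e^{vX}$.

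For this block, truncate $\hat\psi_j$ to high order. Then $X^{3/2}X^{-L_j}\hat\psi_j(X)$ is a finite sum of terms $X^\alpha(\log X)^k$ with vector coefficients, and it tends to $z_j(y)/J(y)$ along $y+\Z$. If such a sum converges along one arithmetic progression, then it converges along the reals. Hence $z_j(y)=J(y)z$ on $\mathcal{Y}$ for a constant vector $z$. Lemma \ref{observablelemma} (ii) gives $C_j=z\eo$. Since $C$ is invertible, the block has size one. Its contribution to $A=\mathsf YC$ is $\varphi(X)\eo$, where $\varphi$ has an asymptotic expansion in the half-strip. By \eqref{blocks}, this expansion is $X^{3/2}e^{vX}\hat\varphi(X)$.

Next, suppose that a small block has $s_j=0$ and $\re c_j=V$. The conjugates of $Q_j$ under $X^{1/p}\mapsto e(1/p)X^{1/p}$ add up to zero, so one of them belongs to a block which is not small. That conjugate is zero, hence $Q_j=0$, a contradiction. Therefore every small block has $s_j<0$, or $s_j=0$ and $\re c_j<V$. This gives the bound for $R_+$.

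Finally, let $|\det B(X)|\asymp|X|^s$. Then $|\det \mathsf Y(X)|=\exp(s|X|\log|X|+O(|X|))$, and we have just seen that $s\le0$. For $\sigma=-$ the same argument applies to the matrix $B(-X-1)^{-1}$, and gives $-s\le0$. Thus $s=0$, which proves the claim on the determinant.
\end{proof}

\subsection{A normal form}

\begin{lem}\label{Ulemma} There is a nonzero stable pair $\U\not\subset\ker\eo$ which is contained in every member of every stable family of nonzero bundles.
\end{lem}

\begin{proof} Let $\Sf$ be such a family. For each $W \in \Sf_\sigma$ not in $\ker\eo$, fix $y_W\notin Z_0$ and $v_W \in W(y_W)$ with $\eo v_W=1$. If $W=\tau_a^*U$ and $X=y_W+\sigma a$, then
\begin{equation}\label{containsphi}
U(-1/X)\ni A(X)v_W=\varphi_\sigma(X)+O(e^{(V-\delta)a}) .
\end{equation}
For large $a$ the first coordinate of this vector is nonzero. By Lemma \ref{stablelemma} (ii), no member of $\Sf$ lies in $\ker\eo$. So \eqref{containsphi} applies to every $U \in \Sf_{-\sigma}$ and all large $a$. It shows that every meromorphic row $\ell$ annihilating $U$ satisfies $\ell(-1/X)\hat\varphi_\sigma(X)=0$ as a formal series. The same then holds for every row annihilating the intersection of all $U\in\Sf_{-\sigma}$. Since $\eo\hat\varphi_\sigma\neq0$, these intersections form a stable pair not contained in $\ker\eo$. Now let $\U$ be a nonzero stable pair of minimal rank, and apply this to $\Sf\cup\{\U\}$.
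\end{proof}

By Lemma \ref{stablelemma} (i), we can multiply $F$ by a $1$-periodic meromorphic matrix with first row $\eo$ so that $\U$ becomes the constant subspace $\C^{d'}\times\{0\}$. The new $F$ is again a minimal modular vector, so all results above apply to it.

Let $\Omega_\sigma$ be a small neighborhood of $I_\sigma$ in the hyperbolic metric of the half-plane $\sigma\re y>-1/2$, of the same radius for both signs. By the Schwarz lemma, $\tau_a\Omega_\sigma\subset\Omega_{-\sigma}$. By Theorem \ref{asymptoticstheorem}, a single nonzero polynomial $\varpi$ clears the poles of $C_\sigma$ and of all $A_a$ in $\overline{\Omega}_\sigma$. Put
\[ M_a(y)=\varpi(y)e^{-Va}A_a(y), \qquad u_a(y)=e^{-Va}\varphi_\sigma(y+\sigma a), \]
where $u_a$ is defined for large $a$. Let $Z \subset \I$ be a nonempty finite set containing the points congruent to $Z_0$ and the zeros of $\varpi$ in $\I$. Let $\xi(y)=1+\log^+(1/\mathrm{dist}(y,Z))$. Below $C$ and $c$ denote large and small positive constants. Theorem \ref{asymptoticstheorem} and Cramer's rule give, for $y\in\I$,
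\begin{gather}
\sup_{\Omega_\sigma}\|M_a\|\le(2a)^C, \qquad \|M_a(y)^{-1}\|\le e^{C(a+\xi(y))} \qquad \textrm{for all } a, \label{M1}\\
M_a(y)=\varpi(y)u_a(y)\eo+O(e^{-\delta a}), \qquad a^{-C}\le|u_a(y)|\le a^C \qquad\textrm{for large } a. \label{M2}
\end{gather}
The first column of $M_a$ lies in $\U$. Hence the last $d-d'$ coordinates of $\hat\varphi_\sigma$ vanish, and we may replace $u_a$ by its projection to $\U$. It also follows from \eqref{M2} that
\begin{equation}\label{M3}
\|M_a(y)\textrm{ on }\C^d/\U\|\ll e^{-\delta a}, \qquad \|\wedge^2M_a(y)\|\ll e^{-\delta a/2}.
\end{equation}
From here on, $v$ denotes a nonzero vector in $\C^d$. Let
\[ Y(v)=\log\frac{|v|}{|\eo v|}\in[0,\infty], \qquad g(y,v,a)=\log\frac{|M_a(y)v|}{|v|} . \]
Using \eqref{M2} if $a\ge C(\xi(y)+Y(v))$ and \eqref{M1} otherwise, we obtain
\begin{equation}\label{loss}
|g(y,v,a)|\ll\log a+\xi(y)+\min\{a,Y(v)\}.
\end{equation}

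\section{Random products}\label{productsection}

Call $y \in \I$ \emph{regular} if $\tau_\omega y\notin Z$ for all words $\omega$, the empty word included. All but countably many points are regular, and so are all rationals with a large denominator. Starting from a regular $y_0$ and from $v_0\neq0$, define a Markov chain by
\[ \PP(a_j=a\mid y_{j-1}=y)=\frac{1+|y|}{(a+|y|)(a+1+|y|)}, \qquad y_j=\tau_{a_j}y_{j-1}, \qquad v_j=M_{a_j}(y_{j-1})v_{j-1}. \]
The chain $|y_j|$ is classical \cite{IK}. The only stationary measure of $y_j$ is the Gauss measure $\mathsf m$, with mass $1/2$ on each half of $\I$. Let $\langle\omega\rangle$ be the continuant of a word $\omega$. We need three facts.
\begin{enumerate}
\item[(P1)] The probability that $(a_1,\ldots,a_n)=\omega$ is $\asymp\langle\omega\rangle^{-2}$, and $|\tau_\omega'|\asymp\langle\omega\rangle^{-2}$ on $\Omega_\sigma$. Conditionally on an initial segment, or on a final segment, of $(a_1,\ldots,a_n)$, the adjacent block equals $\omega$ with probability $\asymp\langle\omega\rangle^{-2}$. The constants are absolute.
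\item[(P2)] $\PP(\xi(y_j)>t)\ll e^{-t}+2^{-j}$.
\item[(P3)] Let $\mathcal{P}$ be the transition operator of $(y_j,[v_j])$ on $\I\times\mathbf{P}^{d-1}(\C)$. If probability measures $\nu_n$ satisfy $\nu_n(f-\mathcal{P}f)\to0$ for all continuous $f$, then every weak limit point is stationary.
\end{enumerate}
In (P1), the probability telescopes to $|\tau_\omega'(y_0)|(1+|y_0|)/(1+|y_n|)$, and $\langle\omega\omega'\rangle\asymp\langle\omega\rangle\langle\omega'\rangle$. Fact (P2) follows since cylinders of depth $j$ have length $O(2^{-j})$. For (P3), functions of $y$ alone show that a limit point has marginal $\mathsf m$, and $\mathcal{P}f$ is bounded and continuous for $y\notin Z$.

\subsection{Stationary measures}

The next lemma adapts Furstenberg's argument \cite{FU} to bundles.

\begin{lem}\label{furstenberglemma} Let $\nu$ be stationary, and let $\ell$ be a meromorphic row over $I_\sigma$ which does not vanish identically on $\U$. Then $\nu\{(y,[v]) : y \in I_\sigma,\ \ell(y)v=0\}=0$.
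\end{lem}

\begin{proof} Write $\nu=\int\nu_y\,\mathrm{d}\mathsf m(y)$. The branches $\tau_a$ have essentially disjoint images, so stationarity means that $\nu_{\tau_ay}=M_a(y)_*\nu_y$ for a.e.\ $y$. For a bundle $U$, the function $f_U(y)=\nu_y(U(y))$ therefore satisfies $f_{\tau_a^*U}=f_U\circ\tau_a$.

Suppose that the claim fails. Among the subbundles of $\ker\ell$ over subintervals which have positive mass, choose $U_0$ of minimal rank. Let $\mathcal{B}$ be the set of its pull-backs $\tau_\omega^*U_0$, over all words whose cylinder lies in the interval of $U_0$. Every subbundle of lower rank of a member of $\mathcal{B}$ is null. Hence distinct members of $\mathcal{B}$ meet in a null set, and only finitely many have mass above any given positive number.

Choose $c>0$ such that $\{f_{U_0}\ge c\}$ has positive measure. This set has relative measure arbitrarily close to $1$ in suitable cylinders. By bounded distortion, there are $U\in\mathcal{B}$ with $f_U\ge c$ outside a set of arbitrarily small measure. By finiteness, some $U\in\mathcal{B}$ has $f_U\ge c$ a.e. All pull-backs of $U$ share this property, so together with $U$ they form a finite stable family. Lemma \ref{Ulemma} gives $\U\subset U$. Thus $\U\subset U_0\subset\ker\ell$, a contradiction.
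\end{proof}

\begin{lem}\label{cesarolemma} Let $\mathcal{K}$ be a set of analytic rows over $I_\sigma$, compact in the uniform norm, none of which vanishes identically on $\U$. For every $\eta>0$ and all large $n_0$, we have
\[ \sum_{0\le j<n_0}\PP\big(y_j\in I_\sigma,\ |\ell(y_j)v_j|\le|v_j|/n_0\big)\le\eta n_0 \]
for all $\ell\in\mathcal{K}$, all regular $y_0$ and all $v_0\neq0$.
\end{lem}

\begin{proof} Otherwise, take counterexamples with $n_0\to\infty$. Along a subsequence the rows converge to some $\ell\in\mathcal{K}$, and the averages of the laws of $(y_j,[v_j])$, $j<n_0$, converge to a measure $\nu$. By (P3), $\nu$ is stationary. For every $\varepsilon>0$ it gives mass at least $\eta$ to the closed set $\{|\ell(y)v|\le\varepsilon|v|\}$. This contradicts Lemma \ref{furstenberglemma}.
\end{proof}

\subsection{Reading the product from the other end}

In this subsection and the next, all matrices and rows are restricted to $\U$. Fix $n$, and define holomorphic rows by
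\[ \ell_n=\eo, \qquad \ell_{j-1}(y)=\ell_j(\tau_{a_j}y)M_{a_j}(y). \]
The row $\ell_j$ is defined on the domain $\Omega_\sigma$ of the half containing $y_j$. It depends only on $a_{j+1},\ldots,a_n$, and $\eo v_n=\ell_j(y_j)v_j$. These rows live in an infinite-dimensional space. We control them by
\[ \Delta(\ell)=\sup_{\Omega_\sigma}\log|\ell|-\int_{I_\sigma}\log|\ell(y)|\,\mathrm{d}y\ge0 . \]

\begin{lem}\label{tightlemma} For every $\eta>0$ there is an $R$ such that $\#\{j\le n:\Delta(\ell_j)>R\}\le\eta n$ outside an event of exponentially small probability, uniformly in $y_0$.
\end{lem}

\begin{proof} The function $\phi=\log|\ell|-\sup\log|\ell|$ is subharmonic and nonpositive on $\Omega_\sigma$, and is at least $-\Delta(\ell)$ at some point of $I_\sigma$. We use the Riesz decomposition and Harnack's inequality. On a fixed neighborhood of $I_\sigma$, they express $\phi$ as the logarithmic potential of a measure of mass $O(\Delta(\ell))$ plus a harmonic function with gradient $O(\Delta(\ell))$. Hence for small $\rho$,
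\[ \int_{I_\sigma}\Big(\sup_{|z-x|\le\rho}\phi(z)-\phi(x)\Big)\mathrm{d}x\ll\Delta(\ell)\,\rho\log\frac1\rho . \]
The cylinders of depth $m$ partition $I_\sigma$, and the corresponding images of $\Omega_\pm$ have diameter $O(2^{-m})$. By (P1) and a change of variables,
\[ \sum_{|\omega|=m}\langle\omega\rangle^{-2}\Delta(\ell\circ\tau_\omega)\ll m2^{-m}\Delta(\ell). \]
Moreover, $\int\xi(\tau_\omega y)\,\mathrm{d}y\ll1+\log\langle\omega\rangle$. So by \eqref{M1}, multiplication by the product $M_\omega$ increases $\Delta$ by at most $O_m(1)$ times the sum of the letters of $\omega$. The square root of this sum has bounded expectation. Fixing a large $m$, we find that $W_j=\Delta(\ell_j)^{1/2}$ satisfies
\[ \E(W_{j-m}\mid a_{j+1},\ldots,a_n)\le W_j/2+C, \]
and that $\E W_j\ll1$ for $n-m<j\le n$.

For large $R$, the conditional expectation of $W_{j-m}+\sqrt R$ is thus at most $\rho_j(W_j+\sqrt R)$, where $\rho_j=4/5$ if $W_j>\sqrt R$, and $\rho_j=1+C/\sqrt R$ otherwise. Dividing by the accumulated factors $\rho_j$ gives a supermartingale along each residue class modulo $m$. Hence $\E\prod_j\rho_j^{-1}\ll1$ along each class. The probability that a class contains more than $\eta n/m$ indices with $W_j>\sqrt R$ is therefore $\ll(1+C/\sqrt R)^{n/m}(4/5)^{\eta n/m}$. This is exponentially small if $R$ is large.
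\end{proof}

\subsection{The non-cancellation lemma}

\begin{lem}\label{keylemma} Uniformly in regular $y_0$ and in $v_0\in\U\setminus\{0\}$,
\[ \PP\Big(Y(v_n)>C\sum_{j=1}^n\big(a_j+\xi(y_{j-1})\big)\Big)\ll e^{-cn}. \]
\end{lem}

\begin{proof} We look for an index $j$ at which $M_{a_j}$ is nearly of rank one, while both $v_{j-1}$ and $\ell_j$ are in general position. Let $\eta$ be a small absolute constant, and take $R$ from Lemma \ref{tightlemma}. Let $\mathcal{K}$ be the set of holomorphic rows on $\Omega_\sigma$ with $\sup|\ell|\le1$ and $\max_{I_\sigma}|\ell|\ge e^{-R}$. It is compact by Montel's theorem, and it contains $\ell/\sup|\ell|$ whenever $\Delta(\ell)\le R$. Take $n_0$ from Lemma \ref{cesarolemma} for $\mathcal{K}\cup\{\varpi\eo\}$ and both signs. All counts below hold outside events of exponentially small probability, and the constants in $O(\eta)$ are absolute.

\emph{The vectors.} Call $j$ \emph{right-good} if $|\varpi(y_j)\eo v_j|>|v_j|/n_0$. This depends only on $a_1,\ldots,a_j$. We apply Lemma \ref{cesarolemma} in consecutive blocks of length $n_0$. By Azuma's inequality, all but $O(\eta n)$ indices are right-good.

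\emph{The rows.} Let $\ell\in\mathcal{K}$. For a word $\omega$ of length less than $n_0$, we consider $\tau_\omega$ on the half of $\I$ which it maps into the domain of $\ell$. The Laurent series $M_\omega(-1/X)\hat\varphi_\pm(X)$ is nonzero. Let $u_\omega$ be its leading coefficient, normalized to have length one. As $a\to\infty$, uniformly in $y$, the vector $M_\omega(\tau_ay)u_a(y)$ has length at least $a^{-C_\omega}$, and its direction tends to $[u_\omega]$.

Call $\omega$ \emph{bad for $\ell$} if $|\ell(\tau_\omega0)u_\omega|<1/n_0$. Apply Lemma \ref{cesarolemma} with the starting point $(\tau_ay,u_a(y))$, for one regular $y$ in each half, and let $a\to\infty$. By (P1) and Fatou's lemma,
\[ \sum_{\omega\textrm{ bad for }\ell}\langle\omega\rangle^{-2}\ll\eta n_0 . \]
Fix a finite set $\mathcal{W}$ of words of length less than $n_0$ such that the other such words have total weight $\sum\langle\omega\rangle^{-2}\le\eta$. Call $j$ \emph{left-good} if
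\[ |\ell_j(\tau_ay)u_a(y)|\ge a^{-C_1}\sup|\ell_j| \qquad\textrm{for all } a\ge C_1\textrm{ and all } y\textrm{ in the relevant half of }\I. \]
This depends only on $a_{j+1},\ldots,a_n$. As $\mathcal{K}$ is equicontinuous and $\mathcal{W}$ is finite, we can choose $C_1$ with the following property. If $\Delta(\ell_j)\le R$, and the word $(a_{j-i+1},\ldots,a_j)$ lies in $\mathcal{W}$ and is not bad for $\ell_j/\sup|\ell_j|$, then $j-i$ is left-good.

Suppose that $j\ge n_0$ and $\Delta(\ell_j)\le R$. By (P1), conditionally on $a_{j+1},\ldots,a_n$, the expected number of indices in $(j-n_0,j]$ which are not left-good is $O(\eta n_0)$. Apply Azuma's inequality along each residue class of $j$ modulo $n_0$, exposing the letters backwards, and average over the classes. The windows with $\Delta(\ell_j)>R$ contribute at most $\eta n$ to this average by Lemma \ref{tightlemma}. Hence all but $O(\eta n)$ indices are left-good.

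\emph{A common index.} Now fix a large integer $a_*\ge C_1$. Conditionally on the earlier letters, or on the later letters, the event $a_j=a_*$ has probability $\asymp a_*^{-2}$. By Azuma's inequality, there are $\gg a_*^{-2}n$ indices with $a_j=a_*$. Exposing the letters forwards, we see that $j-1$ fails to be right-good for only $O(\eta a_*^{-2}n)$ of them. Exposing them backwards, we see that $j$ fails to be left-good for only $O(\eta a_*^{-2}n)$ of them. Since $\eta$ is small, some $j$ has all three properties. By \eqref{M2},
\[ |\eo v_n|=|\ell_j(y_j)M_{a_*}(y_{j-1})v_{j-1}|\ge\big(a_*^{-C_1}/n_0-O(e^{-\delta a_*})\big)\sup|\ell_j|\,|v_{j-1}|\gg|\ell_j(y_j)|\,|v_{j-1}|, \]
provided that $a_*$ was chosen large enough. Finally, let $\Sigma=\sum_{i=1}^n(a_i+\xi(y_{i-1}))$. By \eqref{M1}, we have $|\ell_j(y_j)|\ge e^{-C\Sigma}$ and $|v_n|\le e^{C\Sigma}|v_{j-1}|$, and the claim follows.
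\end{proof}

\subsection{A law of large numbers}

\begin{lem}\label{llnlemma} There is a constant $\lambda\in\R$ with the following property. Fix a regular $y_0$, a vector $v_0\in\C^d\setminus\{0\}$ and $\varepsilon>0$, and let $k=\lceil\log^2n\rceil$. With probability tending to $1$ as $n\to\infty$,
\[ \Big|\log|\eo v_j|-\sum_{i<j}\log|\varpi(y_i)|-\lambda j\Big|\le\varepsilon n \]
for all $\varepsilon n\le j\le n$ such that $a_{j-k+1}+\cdots+a_j\le\sqrt n$.
\end{lem}

\begin{proof} All estimates below hold in probability. Call an array of random variables $w_j\ge0$, $j\le n$, \emph{tame} if $n^{-1}\sum_jw_j\mathbf{1}_{\{w_j>R\}}\to0$ in probability as $n\to\infty$ and then $R\to\infty$. Sums of tame arrays are tame. The array $\log a_j$ is tame, and by \eqref{M1} any product of consecutive matrices among the first $n$ has norm at most $e^{C_2n}$, for a fixed $C_2$. By (P2) and the Borel--Cantelli lemma, almost surely $\xi(y_j)\le3\log j$ for all large $j$. Using (P2) again, we see that $\xi(y_j)$ is tame.

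\emph{Step 1: reduction to $\U$.} Lemma \ref{cesarolemma} with $\ell=\eo$ shows that for every $\eta>0$ there is an $R$ with $\sum_{j<m}\PP(Y(v_j)>R)\le\eta m$ for large $m$. Hence
\[ \E\sum_{j\le m}\min\{a_j,Y(v_{j-1}),m^2\}\le Rm+O(\eta m\log m). \]
Since $\max_{j\le m}a_j\le m^2$ with probability $1-O(1/m)$, the bound \eqref{loss} gives $\log|v_m|=o(m\log m)$. On the other hand, Chebyshev's inequality for the martingale associated with $\min\{a_j,\sqrt m\}$ gives $\sum_{j\le m}a_j\ge cm\log m$.

Take $m=\lceil\kappa n/\log n\rceil$ with a large constant $\kappa$. Then $|v_m|=e^{o(n)}$. By \eqref{M3}, we can write $v_m=v_m'+v_m''$ with $v_m'\in\U$ and $|v_m''|\le e^{-c\kappa n}$. Let $v_j'\in\U$ and $v_j''$ be the images of these vectors at time $j$. Then
\begin{equation}\label{reduction}
|v_m'|=e^{o(n)}, \qquad |v_j''|\le e^{(C_2-c\kappa)n}\quad\textrm{for } m\le j\le n .
\end{equation}

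\emph{Step 2: the exponent.} Let $\nu$ be a stationary measure on $\I\times\mathbf{P}(\U)$. Under the stationary chain, $\PP(a_j+\xi(y_{j-1})>t)\ll1/t$. Lemma \ref{keylemma} with $\asymp\log t$ steps therefore gives $\nu(Y>t)\ll t^{-1/2}$. Consequently $\PP(\min\{a_1,Y(v_0)\}>t)\ll t^{-3/2}$. By \eqref{loss}, $g(y_0,v_0,a_1)$ is integrable, uniformly in $\nu$. Let $\lambda(\nu)$ be its mean.

We claim that $\lambda(\nu)$ does not depend on $\nu$. It is enough to compare two ergodic measures $\nu,\tilde\nu$. Both have marginal $\mathsf m$. By the ergodic theorem there are a regular starting point and two vectors at it whose images $w_n,\tilde w_n$ grow at the exponential rates $\lambda(\nu),\lambda(\tilde\nu)$ almost surely. By Step 1 and \eqref{M3}, both $|w_m|$ and $|\tilde w_m|$ are $e^{o(n)}$, whereas $|w_m\wedge\tilde w_m|\le e^{-c\kappa n}$. Projecting $\tilde w_m$ onto $w_m$, we get
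\[ |\tilde w_n|\le e^{o(n)}|w_n|+e^{(C_2-c\kappa+o(1))n} . \]
For large $\kappa$ this gives $\lambda(\tilde\nu)\le\lambda(\nu)$, and the claim follows by symmetry. Denote the common value by $\lambda_0$.

\emph{Step 3: the length.} Let $g_j=g(y_{j-1},v_{j-1}',a_j)$ for $m<j\le n$. As in Step 2, Lemma \ref{keylemma} and (P2) give $\PP(Y(v_j')>t)\ll t^{-1/2}$ for $j\ge m+k$ and $1\le t\le n^2$. Moreover, $\max_{j\le n}a_j\le n^2$ and $a_{m+1}+\cdots+a_{m+k}=o(n)$. Hence the array $\min\{a_j,Y(v'_{j-1})\}$ is tame, and by \eqref{loss} so is $|g_j|$.

We now follow Breiman \cite{BR}. Fix $t\in(0,1]$, and let $\nu_n$ be the empirical measure of $(y_j,[v_j'])$, $m\le j<tn$. For continuous $f$, the law of large numbers for martingales gives $\nu_n(f-\mathcal{P}f)\to0$. By (P3), every subsequence has a further subsequence along which, almost surely, all limit points of $\nu_n$ are stationary.

Let $g^R$ be $g$ truncated to $[-R,R]$. Its conditional mean given $(y,[v])$ is bounded, and continuous for $y\notin Z$. Thus the average of $g_j^R$ over $m<j\le tn$ approaches the set of stationary means of $g^R$. By Step 2, this set shrinks to $\{\lambda_0\}$ as $R\to\infty$. Tameness removes the truncation, and it also allows us to interpolate between finitely many values of $t$. Together with \eqref{reduction}, this gives
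\[ \max_{m\le j\le n}\big|\log|v_j'|-\lambda_0j\big|=o(n). \]
Since $\big|\log|\varpi|\big|\ll\xi$, the same argument gives $\sum_{i<j}\log|\varpi(y_i)|=j\int\log|\varpi|\,\mathrm{d}\mathsf m+o(n)$, uniformly in $j\le n$.

\emph{Step 4: the first coordinate.} For each $m+k\le j\le n$, apply Lemma \ref{keylemma} to the $k$ steps ending at $j$. Outside an event of probability $O(ne^{-ck})=o(1)$, we get
\[ Y(v_j')\ll\sum_{j-k<i\le j}\big(a_i+\xi(y_{i-1})\big) \qquad \textrm{for all these } j. \]
For the indices in the statement this is $O(\sqrt n)$. If $\kappa$ is large, then $v_j''$ is negligible by \eqref{reduction}. The lemma follows with $\lambda=\lambda_0-\int\log|\varpi|\,\mathrm{d}\mathsf m$.
\end{proof}

\section{Proof of the limit laws}\label{proofsection}

Let $N(y)$ be the denominator of a rational $y$. Fix $n_1 \ge 2$ so large that all fractions $y_0=\pm[0;b_1,\ldots,b_{n_1}]$ are regular. The sum of $N(y_0)^{-2}$ over these fractions is finite.

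We have $F(y_0)\neq0$ for each of them. Indeed, by Dirichlet's theorem $\tau_ay_0$ has a prime denominator for some $a$, and then $\eo A_a(y_0)F(y_0)=J(\tau_ay_0)\neq0$ by (B). We may thus start the chain at $v_0=F(y_0)$. By the definition of $M_a$,
\begin{equation}\label{Jformula}
\log|J(y_j)|=V\sum_{i\le j}a_i+\log|\eo v_j|-\sum_{i<j}\log|\varpi(y_i)| .
\end{equation}
A fraction $x=[0;b_1,\ldots,b_L]$ with $L>n_1$ equals $y_j$ for $j=L-n_1$, the starting point $y_0=(-1)^j[0;b_{j+1},\ldots,b_L]$ and the letters $(a_1,\ldots,a_j)=(b_j,\ldots,b_1)$. By (P1), this path has probability $\asymp N(y_0)^2/N(x)^2$.

\subsection{Random rationals}

\begin{proof}[Proof of Theorem \ref{rationaltheorem}] Fix $\varepsilon>0$, and let $n=\lceil3\log Q\rceil$ and $k=\lceil\log^2n\rceil$. By \cite{DI},
\begin{equation}\label{length}
L/\log Q\to12\pi^{-2}\log2 \qquad\textrm{in probability}.
\end{equation}
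The reals whose first $k$ partial quotients are at most $k^2$ form a union of $Q^{o(1)}$ intervals of total length $1-O(1/k)$. The discrepancy of $\mathcal{F}_Q$ is $O(Q^{-1}\log Q)$. Hence all but a proportion $O(\varepsilon^2)+o(1)$ of the fractions $x\in\mathcal{F}_Q$ satisfy
\[ N(x)>\varepsilon Q, \qquad n/6\le L-n_1\le n, \qquad b_1+\cdots+b_k\le\sqrt n . \]
Call such an $x$ \emph{exceptional} if $\big|\log|J(x)|-V\sum_ib_i-\lambda L\big|>\varepsilon n$.

For fixed $y_0$, let $p_Q(y_0)$ be the probability that the chain started at $y_0$ visits an exceptional fraction. By Lemma \ref{llnlemma} and \eqref{Jformula}, $p_Q(y_0)\to0$ as $Q\to\infty$. Denominators at least double every two steps, so a path visits $O_\varepsilon(1)$ fractions with denominator in $(\varepsilon Q,Q]$. Therefore the proportion of exceptional fractions is
\[ \ll\sum_{x\textrm{ exceptional}}N(x)^{-2}\ll_\varepsilon\sum_{y_0}N(y_0)^{-2}p_Q(y_0). \]
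This tends to $0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}] The function $J_K$ satisfies (A) by Theorem \ref{vectortheorem}, (B) as noted in Section \ref{quantumsection}, and (C) by assumption, with $V=\Vol(K)/(2\pi)$. Bettin and Drappeau \cite{BD1} proved that for $x\sim\mathrm{Unif}(\mathcal{F}_Q)$,
\begin{equation}\label{stable}
\frac{b_1+\cdots+b_L-\frac{12}{\pi^2}\log Q\,\big(\log\log Q+\log\frac6\pi-\gamma_0\big)}{\frac6\pi\log Q}\overset{d}{\to}\mathrm{Stab}(1,1);
\end{equation}
see \cite[Sections 3 and 6]{BO} for this normalization. The claim follows from Theorem \ref{rationaltheorem}, \eqref{length} and \eqref{stable}, with $D_K$ as in \eqref{DK}.
\end{proof}

\subsection{Random reals}

\begin{proof}[Proof of Theorem \ref{realtheorem}] For the first claim it is enough to consider the Lebesgue measure. Under it, the word $(b_1,\ldots,b_n)$ has probability $\asymp N(x_n)^{-2}$. This is comparable to $N(y_0)^{-2}$ times the probability of the corresponding path. Moreover, $b_1+\cdots+b_k\le\sqrt n$ with probability tending to $1$. The first claim now follows from Lemma \ref{llnlemma} with $j=n-n_1$, formula \eqref{Jformula} and dominated convergence in $y_0$.

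For any absolutely continuous distribution, $b_1+\cdots+b_n$ satisfies the limit law \eqref{stable} with $\log Q=\frac{\pi^2}{12\log2}n$; see \cite{HE} and \cite[Section 6.2]{BO}. This gives the second claim.
\end{proof}

\end{document}
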